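\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{proposition}[teo]{Proposition}
\newtheorem{coro}[teo]{Corollary}
\newtheorem{definition}[teo]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[teo]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\ve}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Capa}{Cap}

\begin{document}

\title[Singular sets for the fractional Yamabe problem]{Singular sets for the fractional Lane--Emden and Yamabe equations: necessary and sufficient conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $0<\gamma<n/2$ and $\frac{n}{n-2\gamma}<p\le\frac{n+2\gamma}{n-2\gamma}$. We prove that a compact set is the exact blow-up set of a positive fast-decaying solution of $(-\Delta)^\gamma u=u^p$ in $\R^n$ if and only if it is polar, the only exception being a single point at the critical exponent. For the fractional Yamabe problem we also characterize the closed subsets of the sphere whose complement carries a complete conformal metric of constant positive $Q_\gamma$-curvature, the equation being understood on the whole sphere. For $\gamma\ge1/2$ the criterion is the vanishing of a Bessel capacity, which is new even for scalar curvature. For $\gamma<1/2$ this criterion is false and we give the one that replaces it. The proofs use no gluing and no linear theory. They rest on a degree argument for a complementarity problem and on a removability theorem for singularities at finite distance.
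\end{abstract}

\maketitle

\centerline{AMS subject classification: 35J61, 35R11, 53C18, 31B15}

\section{Introduction}

We determine which compact sets $\Sigma\subset\R^n$ can be the singular set of a solution to
\begin{equation}\label{problem}
(-\Delta)^\gamma u=u^p\quad\text{in }\R^n\setminus\Sigma,\qquad u>0.
\end{equation}
Throughout, $n\ge2$, the order $\gamma\in(0,\frac n2)$ is arbitrary and, unless stated otherwise,
\begin{equation}\label{range}
\frac{n}{n-2\gamma}<p\le p^*:=\frac{n+2\gamma}{n-2\gamma}.
\end{equation}
When $p=p^*$, equation \eqref{problem} says that the metric $u^{4/(n-2\gamma)}|dx|^2$ has fractional curvature $Q_\gamma\equiv1$. The singular Yamabe problem asks for such a metric that is also complete.

Ao, Chan, DelaTorre, Fontelos, Gonz\'alez and Wei \cite{ACDFGW} extended the gluing method of Mazzeo and Pacard \cite{MP1} to $\gamma\in(0,1)$. Their main theorem gives a solution of \eqref{problem} blowing up exactly at $\Sigma$ when $\Sigma$ is a disjoint union of smooth closed sub-manifolds whose dimensions $k_i\le n-2$ satisfy
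\begin{equation}\label{old}
n-\frac{2\gamma(p+1)}{p-1}<k_i<n-\frac{2\gamma p}{p-1}.
\end{equation}
In the range \eqref{range} we remove the restriction on $\gamma$ and all regularity assumptions on $\Sigma$, and we replace \eqref{old} by a necessary and sufficient condition.

We first fix the notion of solution. All measures in this paper are non-negative. Set
\[
I\sigma(x)=\int_{\R^n}\frac{d\sigma(y)}{|x-y|^{n-2\gamma}},
\]
so that $(-\Delta)^{-\gamma}=c_{n,\gamma}I$. An \emph{admissible} solution of \eqref{problem} is a positive function, locally bounded outside $\Sigma$, such that $u=c_{n,\gamma}I(u^p\,dx+\mu)$ for some measure $\mu$ on $\Sigma$. It is a \emph{global} solution if $\mu=0$, so that the equation holds across $\Sigma$ in the sense of distributions. It is \emph{fast-decaying} if $u=O(|x|^{2\gamma-n})$ at infinity. We say that $u$ \emph{blows up exactly at} $\Sigma$ if $u:\R^n\to(0,\infty]$ is continuous and $\Sigma=\{u=\infty\}$. For $\gamma\le1$, every classical solution that blows up exactly at $\Sigma$ is admissible (Section \ref{sub:admissible}).

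A compact set is \emph{polar} if it carries no measure $\tau\neq0$ with $I\tau$ bounded, that is, if its Riesz capacity of order $2\gamma$ is zero. Compact sets of finite $\cH^{n-2\gamma}$ measure are polar, and polar sets have Hausdorff dimension at most $n-2\gamma$.

\begin{teo}\label{teo:blowup}
Let $p$ satisfy \eqref{range} and let $\Sigma\subset\R^n$ be compact and non-empty, with at least two points if $p=p^*$. Then \eqref{problem} has an admissible solution that blows up exactly at $\Sigma$ if and only if $\Sigma$ is polar.

In that case the solution can be chosen global, fast-decaying, smooth outside $\Sigma$, of arbitrarily small $L^p(\R^n)$ norm, and with $u\le C\dist(\cdot,\Sigma)^{-\frac{2\gamma}{p-1}}$.
\end{teo}

Thus sub-manifolds of every dimension $k\le n-2\gamma$ occur, and no others. For $p=p^*$ this is twice the bound in \eqref{old}. The range \eqref{range} is optimal for this statement: for smaller $p>1$ there are no admissible solutions, and for $p\ge p^*$ a single point is not the blow-up set of a fast-decaying one (Proposition \ref{prop:range}).

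Completeness is a stronger requirement than blow-up. Write $\Sp^n=\R^n\cup\{\infty\}$, with the pole chosen outside the singular set. We call a smooth metric $g=u^{4/(n-2\gamma)}|dx|^2$ on $\Sp^n\setminus\Sigma$ \emph{admissible} if $|\Sigma|=0$ and $u=c_{n,\gamma}I\sigma$ outside $\Sigma$ for a finite measure $\sigma$. In other words, the conformal fractional Laplacian of its conformal factor is a non-negative distribution on $\Sp^n$. Its curvature is given by $\sigma=Q_\gamma u^{p^*}dx$ outside $\Sigma$. Let
\begin{equation}\label{Wolff}
d=\frac{n-2\gamma}{2},\qquad W\nu(x)=\int_0^1\Big(\frac{\nu(B(x,r))}{r^d}\Big)^{1/d}\,\frac{dr}{r},
\end{equation}
and let $\Capa$ be the Bessel capacity whose Wolff potential is $W$, namely
\[
\Capa=C_{\alpha,q},\qquad \alpha=\frac{n+2\gamma}{n-2\gamma+2},\quad q=\frac{n-2\gamma+2}{2}.
\]

\begin{teo}\label{teo:complete}
Let $\Sigma\subset\R^n$ be compact, with at least two points. The following are equivalent:
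\begin{itemize}
\item[(a)] $\Sp^n\setminus\Sigma$ carries a complete admissible metric with $Q_\gamma\equiv1$;
\item[(b)] $\Sp^n\setminus\Sigma$ carries a complete admissible metric with $Q_\gamma\ge1$;
\item[(c)] there is a finite measure $\nu$ on $\R^n$ with $(I\nu)^{p^*}dx\le\nu$ and $W\nu\equiv\infty$ on $\Sigma$.
\end{itemize}
When they hold, the metric in \emph{(a)} can be given by a global solution. Moreover:
\begin{itemize}
\item[i.] If $\gamma\ge\frac12$, they hold if and only if $\Capa(\Sigma)=0$.
\item[ii.] If $\gamma<\frac12$, they hold when $\dim_H\Sigma<d$ and they fail when $\cH^d(\Sigma)>0$.
\end{itemize}
If $\Sigma$ is a single point, then \emph{(a)} fails.
\end{teo}

Compact sets with $0<\cH^d(\Sigma)<\infty$ have $\Capa(\Sigma)=0$. So the criterion in \emph{i.}\ is false for every $\gamma<\frac12$. Two special cases of the theorem deserve a separate statement.

\begin{coro}\label{coro:manifolds}
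Let $\Sigma$ be a finite union of smooth compact sub-manifolds of dimensions $k_i\ge0$, containing at least two points. They may intersect or have boundary. Then $\Sp^n\setminus\Sigma$ carries a complete admissible metric with $Q_\gamma\equiv1$ if and only if $k_i\le\frac{n-2\gamma}{2}$ for all $i$.
\end{coro}

\begin{coro}\label{coro:scalar}
Let $n\ge3$. A domain $\Omega\subsetneq\Sp^n$ carries a complete conformal metric of constant positive scalar curvature if and only if $\Sp^n\setminus\Omega$ has at least two points and $C_{1+\frac2n,\frac n2}(\Sp^n\setminus\Omega)=0$.
\end{coro}

Admissibility is automatic in Corollary \ref{coro:scalar}. For higher orders some hypothesis of this kind is needed, since the hyperbolic metric on a ball has constant positive $Q_2$.

\bigskip

The method is as follows. In Section \ref{sec:estimates} we use moving spheres to obtain a Harnack inequality, with a universal constant, for every solution other than a standard bubble. This gives compactness.

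In Section \ref{sec:isolated} we construct solutions with finitely many singularities. We impose finitely many inequalities $\Phi_i(u)\ge1$, and attach to each one a source near a point $x_i\in\Sigma$, which is allowed to be non-zero only when $\Phi_i(u)=1$. Degree theory solves this problem, provided that an a priori bound on the total mass holds.

In Section \ref{sec:general} we add more inequalities, at smaller and smaller scales. They require either that $u$ be large near $\Sigma$, or that $\Sigma$ be far away in the conformal metric. The key observation is that a new source can only appear where the corresponding quantity is bounded. If such points are removable singularities, then the mass bound is inherited from one stage to the next by compactness alone.

Removability is immediate in the setting of Theorem \ref{teo:blowup}. For Theorem \ref{teo:complete} it is the main analytic step, and it is proved in Section \ref{sec:conformal}, where the threshold $\gamma=\frac12$ appears. Section \ref{sec:conclusion} assembles the proofs, and the Appendix states the results that we quote.

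If $u$ is only required to be unbounded near each point of $\Sigma$, the same construction shows that there is no restriction on the size of $\Sigma$.

\begin{teo}\label{teo:support}
Let $p$ and $\Sigma$ be as in Theorem \ref{teo:blowup}, with $\Sigma$ not necessarily polar. There is a fast-decaying global solution $u\in L^p(\R^n)$ that is smooth outside $\Sigma$ and essentially unbounded in every neighborhood of every point of $\Sigma$.
\end{teo}

\begin{remark}
Two things provided by gluing are not recovered here. We do not obtain the asymptotic profile of $u$ at $\Sigma$. Also, for $k_i>0$ condition \eqref{old} allows some exponents $p>p^*$, for which we prove no existence result.
\end{remark}

We end with a review of earlier work. For $\gamma=1$, Schoen and Yau \cite{SY} proved that $\dim_H\Sigma\le\frac{n-2}2$ is necessary for a complete metric of constant positive scalar curvature. Such metrics were constructed by Schoen \cite{Schoen} for finite sets, and by Pacard \cite{Pacard2} and Mazzeo and Pacard \cite{MP1,MP2} for sub-manifolds. The result closest to Theorem \ref{teo:complete} is the recent one of Li and Zhang \cite{LZ}. They prove existence for $\gamma=1$ whenever $\Sigma$ has at least two points and $\dim_H\Sigma<\frac{n-2}{2}$, and they do not treat the borderline dimension. Their construction also adds finitely many punctures at a time, by gluing Delaunay ends, and our Lemma \ref{lemma:small} adapts one of their estimates. The capacity in Corollary \ref{coro:scalar}, and the link between $W$ and completeness, come from Karakhanyan's work on scalar-flat metrics \cite{Karakhanyan}. The negative case was settled by Labutin \cite{Labutin}.

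For $\gamma\ne1$, dimension restrictions were studied in \cite{GMS,AGHW}. Besides \cite{ACDFGW}, existence was known for finite sets \cite{ADGW,AWY}, for sub-manifolds when $\gamma=2$ \cite{HS}, and for sub-manifolds of dimension $\frac{n-1}2$ when $\gamma=\frac12$ \cite{CD}. Corollary \ref{coro:manifolds} proves the existence assertion of Conjecture 2 in \cite{AWY}. Weak solutions with large singular sets, as in Theorem \ref{teo:support}, were found in \cite{Pacard1,CL,ACGW} for $\gamma\le1$ under restrictions on $n$ or $p$.

\section{A priori estimates}\label{sec:estimates}

Set $a=n-2\gamma=2d$. After multiplying $u$ by a constant we may drop the factor $c_{n,\gamma}$ from the equation, and we do so from now on.

\subsection{Riesz potentials}

A potential $u=I\sigma\not\equiv\infty$ is lower semicontinuous and determines $\sigma$. We call $M(u)=\sigma(\R^n)$ its \emph{mass}, and we put
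\[
u(x;r)=\int(r+|x-y|)^{-a}\,d\sigma(y),\qquad 0\le r\le\infty.
\]
As a function of $r$, this decreases continuously from $u(x;0)=u(x)$ to $u(x;\infty)=0$. Comparing kernels gives
\begin{align}
&u(x;r+|x-y|)\le u(y;r),\qquad u(x;r)\le2^au(y;r)\quad\text{if }|x-y|\le r,\label{shift}\\
&\sigma(B(x,r))\le(2r)^au(x;r),\qquad \int_{B(x,r)}u\,dy\le Cr^nu(x;r).\label{average}
\end{align}
Suppose that $\sigma\ge u^p\,dx$ for some $p>1$. Since $u\ge u(x;r)$ on $B(x,r)$, the first inequality in \eqref{average} yields
\begin{equation}\label{universal}
u(x;r)\le Cr^{-\frac{2\gamma}{p-1}}.
\end{equation}
In particular, such a $\sigma$ has no atoms if $p>n/a$.

For potentials of finite mass, $u_k\to u$ will mean that $\int\phi\,d\sigma_k\to\int\phi\,d\sigma$ for all bounded continuous $\phi$. This convergence is metrizable. It implies that $M(u_k)\to M(u)$, and that $u_k(x_k;r)\to u(x;r)$ whenever $x_k\to x$ and $r>0$. Hence $u\le\liminf u_k$ pointwise. It also implies convergence in $L^1_{loc}$, because $u_k(\cdot;r)\to u_k$ in $L^1_{loc}$ as $r\to0$, uniformly in $k$.

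\begin{definition}
Let $q>1$ and let $A$ be compact, possibly empty. We denote by $\cS_q(A)$ the set of potentials $u=I\sigma$ that are locally bounded outside $A$ and satisfy $\sigma=u^q\,dx+\mu$ for some measure $\mu$ on $A$.
\end{definition}

Such a $u$ is either zero or positive, and it is smooth outside $A$ by the usual bootstrap. The non-zero elements of $\cS_{p^*}(\emptyset)$ are the \emph{bubbles} of Lemma \ref{known:bubble}.

\subsection{A Harnack inequality}

The next proof uses the integral form of the method of moving spheres, due to Li \cite{Li}. See \cite{JQSX,JX} for its use near singularities.

\begin{proposition}\label{prop:Harnack}
There is $C_0=C_0(n,\gamma)\geq1$ with the following property. Let $1<q\le p^*$ and $u\in\cS_q(A)$. Unless $q=p^*$ and $u$ is a bubble,
\begin{equation}\label{Harnack}
u(y)\le C_0\,u\big(y;\dist(y,A)\big)\quad\text{for all }y\in\R^n.
\end{equation}
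\end{proposition}

\begin{proof}
Assume $u>0$. We claim that, for $x\notin A$ and $|e|=1$,
\begin{equation}\label{monotone}
t\mapsto t^d\,u(x+te)\quad\text{is non-decreasing on }(0,\dist(x,A)).
\end{equation}
Take $x=0$ and fix $R<\dist(0,A)$. For $0<\lambda\le R$ and $0<|y|<\lambda$, set
\[
y^*=\frac{\lambda^2y}{|y|^2},\qquad u^\lambda(y)=\Big(\frac{\lambda}{|y|}\Big)^au(y^*),\qquad k(y,z)=|y-z|^{-a}-\Big(\frac\lambda{|y|}\Big)^a|y^*-z|^{-a}.
\]
Since $\lambda^{-2}|y|^2|y^*-z|^2=|y-z|^2+\lambda^{-2}(\lambda^2-|y|^2)(\lambda^2-|z|^2)$, the kernel $k$ is positive for $|z|<\lambda$ and negative for $|z|>\lambda$. Also $k(y,z^*)=-(|z|/\lambda)^ak(y,z)$. Changing variables in $u-u^\lambda=\int k\,d\sigma$, we obtain, with $\beta=n+2\gamma-aq\ge0$,
\begin{equation}\label{spheres}
u^\lambda(y)-u(y)=\int_{B_\lambda}k(y,z)\Big[\Big(\frac{\lambda}{|z|}\Big)^{\beta}u^\lambda(z)^q-u(z)^q\Big]dz+\int_A|k(y,z)|\,d\mu(z).
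\end{equation}

Let $E_\lambda=\{y\in B_\lambda\setminus\{0\}:u^\lambda(y)<u(y)\}$ and $\phi=(u-u^\lambda)1_{E_\lambda}$. As $u$ is bounded on $B_R$, \eqref{spheres} gives
\[
\phi\le CI\phi\le C|E_\lambda|^{2\gamma/n}\sup\phi,
\]
with $C$ independent of $\lambda$. So there is $\eta>0$ such that $E_\lambda=\emptyset$ whenever $|E_\lambda|<\eta$. In particular, $J=\{\lambda\in(0,R]:E_\lambda=\emptyset\}$ contains all small $\lambda$. Since $u\in L^1_{loc}$, the map $\lambda\mapsto u^\lambda$ is continuous in measure on $B_R$. It follows that $J$ is closed in $(0,R]$.

Let $\lambda\in J$. If $u^\lambda=u$ at some point of $B_\lambda\setminus\{0\}$, then \eqref{spheres} forces $\mu=0$, $\beta=0$ and $u^\lambda=u$ a.e. Then $u$ is bounded, so it is a bubble, which we have excluded. Therefore $u^\lambda>u$ in $B_\lambda\setminus\{0\}$, and $|E_{\lambda'}|\to0$ as $\lambda'\to\lambda$. So $J$ is also open, and $J=(0,R]$. Taking $\lambda=\sqrt{t_1t_2}$ and $y=t_1e$, for $t_1<t_2$, proves \eqref{monotone}.

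Now let $0<r<\dist(y,A)$ and $0<|z-y|<r/3$. Applying \eqref{monotone} at $x=2y-z$ gives $u(y)\le2^du(z)$. Averaging in $z$ and using \eqref{average}, we get $u(y)\le C_0u(y;r)$. Finally let $r\uparrow\dist(y,A)$.
\end{proof}

We write $\cS^H_q(A)$ for the set of $u\in\cS_q(A)$ that satisfy \eqref{Harnack}. Both classes increase with $A$, and $\cS^H_q(\emptyset)=\{0\}$. By \eqref{shift}, every $u\in\cS_q^H(A)$ with $A\neq\emptyset$ satisfies
\begin{equation}\label{nearest}
u(y)\le C_0\,u(x)\ \text{ if $x$ is a point of $A$ nearest to $y$},\qquad u(y)\le\frac{C_0M(u)}{\dist(y,A)^a}.
\end{equation}

\begin{lemma}[Compactness]\label{lemma:compact}
Let $u_k\in\cS^H_{q_k}(A_k)$, where $q_k\to p$, the masses $M(u_k)$ are bounded, and the sets $A_k$ lie in a fixed ball. Then $(u_k)$ has a convergent subsequence. If $u_k\to u$, then $u\in\cS_p^H(A)$ for $A=\bigcap_j\overline{\bigcup_{k\ge j}A_k}$.
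\end{lemma}

\begin{proof}
The second bound in \eqref{nearest} and $ap>n$ show that the measures $\sigma_k$ are tight. This proves the first claim. Suppose that $u_k\to u$. If $0<r<\dist(y,A)$, then
\[
u(y)\le\liminf u_k(y)\le C_0\lim u_k(y;r)=C_0u(y;r),
\]
which gives \eqref{Harnack}. Along a subsequence $u_k\to u$ a.e., so $\sigma\ge u^p\,dx$ by Fatou's lemma. On a compact set disjoint from $A$, the $u_k$ are uniformly bounded for large $k$. Hence $\sigma=u^p\,dx$ outside $A$.
\end{proof}

\subsection{The range of exponents}

\begin{proposition}\label{prop:range}
If $1<p\le n/a$, then \eqref{problem} has no admissible solution. If $p\ge p^*$ and $\Sigma=\{0\}$, the only fast-decaying admissible solutions are the bubbles, for $p=p^*$.
\end{proposition}

\begin{proof}
For $p\le n/a$, \eqref{average} and \eqref{universal} show that $\sigma(B_R)$ stays bounded as $R\to\infty$. But $u\ge c(1+|x|)^{-a}$ gives $\int u^p=\infty$.

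In the second case $\mu=0$, since there are no atoms. The Kelvin transform $v=u^1$ is locally bounded and solves $v=I(|x|^bv^p)$ with $b=ap-n-2\gamma\ge0$. If $b=0$, then $v$ is a bubble, and so is $u$. If $b>0$, then for spheres centered at the origin \eqref{spheres} holds for $v$, with the bracket replaced by $|z|^b[(\lambda/|z|)^b(v^\lambda)^p-v^p]$. The proof of \eqref{monotone} shows that $t^dv(te)$ is non-decreasing on $(0,\infty)$. Hence $u\ge c|x|^{-d}$ in $B_1$. This contradicts \eqref{average} and \eqref{universal}, because $d>\frac{2\gamma}{p-1}$.
\end{proof}

\section{Solutions with isolated singularities}\label{sec:isolated}

In this section and the next, $p$ satisfies \eqref{range} and $\Sigma$ is a non-empty compact set, with at least two points if $p=p^*$.

\subsection{Constraints}

A \emph{constraint} is a pair $(x,\Phi)$, where $x\in\Sigma$ and $\Phi\ge0$ is a continuous function on the potentials of finite mass that vanishes only at $u=0$. We say that $u$ \emph{satisfies} it if $\Phi(u)\ge1$. For a finite family $\cF$ of constraints, the \emph{active set} of $u$ is
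\[
A_\cF(u)=\{x:\ (x,\Phi)\in\cF\text{ for some $\Phi$ with }\Phi(u)\le1\}.
\]
By continuity,
\begin{equation}\label{active}
u_k\to u\quad\Longrightarrow\quad A_\cF(u_k)\subset A_\cF(u)\ \text{ for large }k.
\end{equation}
We begin with a family that excludes bubbles. This is the only place in the construction where two points are needed.

\begin{lemma}\label{lemma:initial}
For every small $m>0$ there is a finite family $\cF_0$ such that:
\begin{itemize}
\item[i.] if $p=p^*$, no bubble of mass at most $m$ satisfies all constraints in $\cF_0$;
\item[ii.] there is no $u$ with $M(u)=m$ and $u\in\cS_p^H(A_{\cF_0}(u))$.
\end{itemize}
\end{lemma}

\begin{proof}
If $p<p^*$, take $\cF_0=\emptyset$. If $p=p^*$, fix $x_1\ne x_2$ in $\Sigma$ and put $L=2(|x_1-x_2|/2)^{-a}$. Let $\cF_0$ consist of the two pairs $(x_i,\Phi_i)$ with $\Phi_i(u)=u(x_i;\delta)/(Lm)$, where $\delta>0$ is to be chosen. A bubble $U$ centered at $\xi$ satisfies $U\le M(U)|\cdot-\xi|^{-a}$. One of the $x_i$ is at distance at least $|x_1-x_2|/2$ from $\xi$, so \emph{i.}\ holds.

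Suppose that \emph{ii.}\ fails for a sequence $\delta_k\to0$, with functions $u_k$. We may assume that they have the same active set $A\neq\emptyset$ and, by Lemma \ref{lemma:compact}, that $u_k\to u\in\cS_p^H(A)$. For $x\in A$ and $r>0$ we have $u(x;r)=\lim u_k(x;r)\le Lm$. So $u\le Lm$ on $A$, and \eqref{nearest} gives
\[
u\le C_0m\min\{L,\dist(\cdot,A)^{-a}\}.
\]
Since there are no atoms, $m=\int u^p\le Cm^p$, with $C$ independent of $m$. This is false for small $m$.
\end{proof}

Fix such $m$ and $\cF_0$. For a finite family $\cF\supset\cF_0$, let
\[
\cK(\cF)=\big\{u:\ u\in\cS_p(A_\cF(u)),\ M(u)\le m,\ u\text{ satisfies the constraints in }\cF_0\big\}.
\]
By \emph{i.}\ and Proposition \ref{prop:Harnack}, every $u\in\cK(\cF)$ belongs to $\cS^H_p(A_\cF(u))$. By Lemma \ref{lemma:compact} and \eqref{active}, $\cK(\cF)$ is compact. We call $\cF$ \emph{tame} if $M<m$ on $\cK(\cF)$. By \emph{ii.}, $\cF_0$ is tame.

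\subsection{The degree argument}

\begin{proposition}\label{prop:degree}
If $\cF$ is tame, then some $u\in\cK(\cF)$ satisfies all constraints in $\cF$.
\end{proposition}

\begin{proof}
Write $\cF=\{(x_i,\Phi_i)\}_{i=1}^N$.

\medskip
\textbf{Step 1:} (An approximate problem) Fix $b\in(n/p,a)$. For small $\ve>0$, the exponent $q=p-\ve$ satisfies $q>1$ and $bq>n$. Let $\chi_i$ be a smooth probability density supported in $B(x_i,\ve)$. Let $X$ be the Banach space of continuous functions with $\|u\|=\sup(1+|x|)^b|u|<\infty$, and let $P$ be the cone of pairs $(u,t)\in X\times\R^N$ with $u\ge0$ and all $t_i\ge0$. For $\ell\in[0,1]^N$ define $T_\ell:P\to P$ by
\[
T_\ell(u,t)=\Big(If,\ \big((t_i+\ell_i-\Phi_i(If))_+\big)_{i=1}^N\Big),\qquad f=f(u,t)=u^q+\sum_it_i\chi_i .
\]
On bounded subsets of $P$ we have $f\le C(1+|x|)^{-bq}$. So the functions $If$ are equicontinuous and bounded by $C(1+|x|)^{-a}$. Hence $(\ell,u,t)\mapsto T_\ell(u,t)$ is continuous and compact.

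A fixed point of $T_\ell$ satisfies
\begin{equation}\label{complementarity}
u=I\Big(u^q+\sum_it_i\chi_i\Big),\qquad\Phi_i(u)\ge\ell_i,\qquad\Phi_i(u)=\ell_i\ \text{ if }t_i>0.
\end{equation}
In particular $t_i=0$ when $\ell_i=0$. Since $q<p^*$, Proposition \ref{prop:Harnack} gives
\begin{equation}\label{approxH}
u\in\cS_q^H\Big(\bigcup_{t_i>0}\overline{B(x_i,\ve)}\Big).
\end{equation}

\medskip
\textbf{Step 2:} (A bound for fixed $\ve$) We claim that there is $R=R(\ve)$ such that $\|u\|<R$ for all $\ell$ and all fixed points with $M(u)\le m$. By \eqref{nearest}, it is enough to bound $\max u$. We use the blow-up argument of \cite{GS}.

Suppose that $h_k=\max u_k=u_k(z_k)\to\infty$, and set $v_k(x)=h_k^{-1}u_k(z_k+h_k^{(1-q)/(2\gamma)}x)$. Then $v_k\le v_k(0)=1$ and $v_k=I(v_k^q+g_k)$, where $g_k\ge0$ tends to zero uniformly because $t_i\le m$. The contribution of $\{|y|>\rho\}$ to this potential is at most $1$ at the origin, so its gradient is at most $C/\rho$ in $B_{\rho/2}$. The remaining part has bounded density. Hence a subsequence of $v_k$ converges locally uniformly to some $v$ with $v(0)=1$. Letting $k\to\infty$ and then $\rho\to\infty$, we find $v=I(v^q)+c$ for a constant $c\ge0$. Since $I(1)\equiv\infty$, we have $c=0$. Thus $v\in\cS_q(\emptyset)=\{0\}$, a contradiction.

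\medskip
\textbf{Step 3:} (The index at $\ell=0$) The set
\[
\mathcal O=\Big\{(u,t)\in P:\ \|u\|<R,\ \int f(u,t)\,dx<m\Big\}
\]
is bounded and relatively open in $P$. We use the fixed point index in $P$, see \cite[Section 11]{Amann}. By \eqref{approxH}, the origin is the only fixed point of $T_0$. For $\theta\in[0,1]$, a fixed point of $\theta T_0$ has $t=0$, since $t_i>0$ would give $\theta(t_i-\Phi_i(If))_+<t_i$. It therefore satisfies $\|u\|\le C\|u\|^q$, so a fixed neighborhood of the origin contains no non-zero fixed point of any $\theta T_0$. By excision and homotopy invariance, the index of $T_0$ in $\mathcal O$ is $1$.

\medskip
\textbf{Step 4:} (Homotopy) Join $\ell=0$ to $\ell=(1,\dots,1)$ by two segments. Along the first we raise the coordinates that belong to $\cF_0$, and along the second we raise the others. We claim that, for small $\ve$, no $T_\ell$ on this path has a fixed point on $\partial\mathcal O$.

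Otherwise, by Step 2, there are $\ve_k\to0$ and fixed points with $M(u_k)=m$. We may assume that they all belong to the same segment and have the same set $\{i:t_i>0\}$. Let $A$ be the corresponding set of points $x_i$. By \eqref{approxH} and Lemma \ref{lemma:compact}, a subsequence converges to some $u\in\cS_p^H(A)$ with $M(u)=m$. Now we pass to the limit in \eqref{complementarity}. On the first segment we get $A\subset A_{\cF_0}(u)$, contradicting Lemma \ref{lemma:initial}. On the second we get that $A\subset A_\cF(u)$ and that $u$ satisfies the constraints in $\cF_0$. Then $u\in\cK(\cF)$, contradicting tameness.

Consequently, $T_{(1,\dots,1)}$ has a fixed point in $\mathcal O$ for all small $\ve$. The same passage to the limit gives the required $u$.
\end{proof}

\section{General singular sets}\label{sec:general}

For $0\le\delta\le\frac12$, let $\Psi_\delta(u,x)$ denote one of the two quantities
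\begin{equation}\label{gauges}
V_\delta(u,x)=u(x;\delta),\qquad G_\delta(u,x)=\int_\delta^1u(x;r)^{1/d}\,dr.
\end{equation}
The first detects blow-up and, as we shall see, the second detects completeness. For $\delta>0$, $\Psi_\delta$ is jointly continuous and vanishes only when $u=0$. It increases to $\Psi_0$ as $\delta\downarrow0$. By \eqref{shift}, there is $c=c(n,\gamma)>0$ with
\begin{equation}\label{net}
\Psi_\delta(u,x)\ge c\,\Psi_\delta(u,x')\quad\text{if }|x-x'|\le\delta.
\end{equation}

\begin{definition}\label{def:removable}
A compact set $E$ is \emph{$\Psi$-removable} if the following holds. Whenever $A\subset E$ is compact, $F$ is finite, $u\in\cS_p(A\cup F)$ has finite mass and $\Psi_0(u,\cdot)$ is bounded on $A$, we have $u\in\cS_p(F)$.
\end{definition}

\begin{proposition}\label{prop:main}
Let $E_1\subset E_2\subset\dots\subset\Sigma$ be non-empty $\Psi$-removable compact sets. Then there is $u\in\cS_p^H(\Sigma)$ with $u=I(u^p)$, $M(u)\le m$ and $\Psi_0(u,\cdot)\equiv\infty$ on $\bigcup_jE_j$.
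\end{proposition}

\begin{proof}
\textbf{Step 1:} (Adding constraints) Fix $j\ge1$ and a finite family $\cF\supset\cF_0$. For $\delta>0$ choose a finite $\delta$-dense subset $N_\delta$ of $E_j$, and set
\[
\cF^\delta=\cF\cup\big\{\big(x,\ j^{-1}\Psi_\delta(\cdot,x)\big):\ x\in N_\delta\big\}.
\]
We claim that, if $\delta_k\to0$ and $u_k\in\cK(\cF^{\delta_k})$, then a subsequence converges to an element of $\cK(\cF)$.

By Lemma \ref{lemma:compact} we may assume that $u_k\to u$. Put
\[
F=A_\cF(u),\qquad A_k=\{x\in N_{\delta_k}:\Psi_{\delta_k}(u_k,x)\le j\}.
\]
By \eqref{active}, $u_k\in\cS_p^H(A_k\cup F)$ for large $k$. Hence $u\in\cS_p(A\cup F)$, where $A\subset E_j$ is the upper limit of the sets $A_k$. Each $x\in A$ is the limit of points $x_k\in A_k$ along a subsequence. For every $\delta>0$ this gives
\[
\Psi_\delta(u,x)=\lim\Psi_\delta(u_k,x_k)\le\limsup\Psi_{\delta_k}(u_k,x_k)\le j.
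\]
So $\Psi_0(u,\cdot)\le j$ on $A$, and $u\in\cS_p(F)$ by removability. The other conditions defining $\cK(\cF)$ are closed, and the claim follows.

As a consequence, if a continuous function satisfies a strict inequality on $\cK(\cF)$, then it satisfies the same inequality on $\cK(\cF^\delta)$ for all small $\delta$.

\medskip
\textbf{Step 2:} (Induction) To prevent a measure from forming on $\Sigma$ in the limit, we use the continuous functions
\[
D_L(u)=M(u)-\int_{B_L}\min\{u,L\}^p\,dx.
\]
If $\sigma=u^p\,dx+\mu$, they decrease to $\mu(\R^n)$ as $L\to\infty$. On $\cK(\cF)$ this limit is zero, since $\mu$ lives on a finite set and has no atoms. By Dini's theorem, the convergence is uniform there.

We now construct tame families $\cF_0\subset\cF_1\subset\cdots$ and numbers $L_1,L_2,\dots$ such that
\begin{equation}\label{defect}
D_{L_i}<1/i\quad\text{on }\cK(\cF_j),\qquad1\le i\le j.
\end{equation}
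Given $\cF_{j-1}$, apply Step 1 and take $\cF_j=\cF_{j-1}^{\delta_j}$, with $\delta_j$ so small that the inequalities $M<m$ and $D_{L_i}<1/i$, $i<j$, persist on $\cK(\cF_j)$. Then choose $L_j$ by Dini's theorem.

\medskip
\textbf{Step 3:} (The limit) Proposition \ref{prop:degree} gives $u_j\in\cK(\cF_j)$ satisfying all constraints in $\cF_j$. A subsequence converges to some $u\in\cS_p^H(\Sigma)$, which satisfies all constraints in $\bigcup_j\cF_j$. By \eqref{defect}, $\mu(\R^n)\le D_{L_i}(u)\le1/i$ for all $i$, so $u=I(u^p)$. Finally, if $x\in E_i$, then \eqref{net} gives $\Psi_0(u,x)\ge\Psi_{\delta_j}(u,x)\ge cj$ for every $j\ge i$.
\end{proof}

For the first quantity in \eqref{gauges}, removability is easy.

\begin{lemma}\label{lemma:polar}
Every compact polar set is $V$-removable.
\end{lemma}

\begin{proof}
Let $u,A,F$ be as in Definition \ref{def:removable}. There is nothing to prove if $p=p^*$ and $u$ is a bubble, so we may assume $u\in\cS_p^H(A\cup F)$. Let $x_0\in A\setminus F$. If $y$ is close to $x_0$, its nearest points in $A\cup F$ lie in $A$. By \eqref{nearest}, $u$ is bounded near $x_0$. The restriction of $\mu$ to a small ball around $x_0$ then has bounded potential. It is carried by the polar set $A$, so it vanishes.
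\end{proof}

\section{The conformal case}\label{sec:conformal}

In this section $p=p^*$, so that $p-1=2\gamma/d$ and $dp=n-d$. We write $G(u,x)$ for $G_0(u,x)$. Our main goal is the following removability theorem.

\begin{proposition}\label{prop:removable}
Assume either that $\gamma\ge\frac12$ and $\Capa(\Sigma)=0$, or that condition \emph{(c)} of Theorem \ref{teo:complete} holds. Then $\Sigma$ is $G$-removable.
\end{proposition}

\subsection{Completeness and the Wolff potential}

For $u=I\sigma$ of finite mass,
\begin{equation}\label{WG}
\tfrac14W\sigma(x)\le G(u,x)\le C\big(W\sigma(x)+M(u)^{1/d}\big).
\end{equation}
The first inequality follows from \eqref{average}. For the second, put $\theta_j=2^{jd}\sigma(B(x,2^{-j}))$ and note that
\[
2^{-kd}u(x;2^{-k})\le C2^{-kd}M(u)+C\sum_{j=1}^k2^{-(k-j)d}\theta_j .
\]
Then use that convolution with a decaying geometric sequence is bounded on $\ell^{1/d}$.

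\begin{lemma}\label{lemma:complete}
An admissible metric $g=(I\sigma)^{2/d}|dx|^2$ on $\Sp^n\setminus\Sigma$ is complete if and only if $W\sigma\equiv\infty$ on $\Sigma$.
\end{lemma}

\begin{proof}
Let $u=I\sigma$. Since $u\ge c(1+|x|)^{-a}$, the metric $g$ dominates a multiple of the round one. So it is incomplete exactly when some curve in $\R^n\setminus\Sigma$ with $\int u^{1/d}\,ds<\infty$ converges to a point $x\in\Sigma$. As $u(y)\ge u(x;|x-y|)$, such a curve forces $G(u,x)<\infty$, and hence $W\sigma(x)<\infty$.

Conversely, suppose that $W\sigma(x)<\infty$ for some $x\in\Sigma$. Let $B^k=B(x,2^{-k})$ and $b_k=2^{-k}u(x;2^{-k})^{1/d}$ for $k\ge0$. By \eqref{WG}, $\sum b_k<\infty$. Let $L(y,z)=\int_{[y,z]}u^{1/d}\,ds$ and $\kappa=\min\{1,d\}$. We claim that the mean of $L^\kappa$ over $B^k\times B^{k+1}$ is at most $Cb_k^\kappa$.

If $d\ge1$, this follows from Jensen's inequality. Indeed, for each $t\in[0,1]$ the mean of $u((1-t)y+tz)$ is at most $Cu(x;2^{-k})$, by \eqref{average}. If $d<1$, Minkowski's inequality gives
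\[
L(y,z)^d\le\int\Big(\int_{[y,z]}|\cdot-\xi|^{-2}\,ds\Big)^d\,d\sigma(\xi).
\]
For $|\xi-x|\ge2^{1-k}$ the integrand is at most $C2^{-kd}|\xi-x|^{-a}$. For the other $\xi$ it is at most $(\pi/h)^d$, where $h$ is the distance from $\xi$ to the line through $y$ and $z$. Integrating in $y$ with $z-y$ fixed, and using $d<n-1$, we see that $h^{-d}$ has mean at most $C2^{kd}$. This proves the claim.

By Chebyshev's inequality there is a constant $C'$ with the following property. The set $Y_k$ of those $y\in B^k$ for which $L(y,z)\le C'b_k$ for more than half of the $z\in B^{k+1}$ fills more than half of $B^k$. So we can choose $y_0\in Y_0\setminus\Sigma$, and then $y_{k+1}\in Y_{k+1}$ with $L(y_k,y_{k+1})\le C'b_k$. The polygonal path through these points ends at $x$ and has $\int u^{1/d}ds<\infty$. Stopping it when it first meets $\Sigma$ shows that $g$ is incomplete.
\end{proof}

\begin{lemma}\label{lemma:capacity}
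If $W\nu\equiv\infty$ on $\Sigma$ for some finite measure $\nu$, then $\Capa(\Sigma)=0$.
\end{lemma}

\begin{proof}
Let $\tau\ne0$ be a finite measure on $\Sigma$. By the differentiation theorem for measures, $\nu(B(x,r))/\tau(B(x,r))$ stays bounded as $r\to0$ for $\tau$-a.e.\ $x$. So $W\tau=\infty$ $\tau$-a.e., and Lemma \ref{known:Wolff} applies.
\end{proof}

\subsection{Removability}

\begin{lemma}[$\ve$-regularity]\label{lemma:eps}
There is $\ve=\ve(n,\gamma)>0$ with the following property. Assume that $\gamma\ge\frac12$ or that \emph{(c)} holds. Let $u=I(u^p)$ have finite mass, and suppose that
\begin{equation}\label{small}
\int_0^{r_0}u(y;r)^{1/d}\,dr\le\ve\quad\text{for all }y\in B(x_0,r_0).
\end{equation}
If $u$ is locally bounded in $B(x_0,r_0)\setminus\Sigma$, then it is bounded in $B(x_0,r_0/2)$.
\end{lemma}

\begin{proof}
Let $\sigma=u^p\,dx$, $y\in B(x_0,r_0)$ and $0<r\le r_0$. From $u(y)=a\int_0^\infty\sigma(B(y,t))t^{-a-1}dt$ we get
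\begin{equation}\label{layer}
u(y)\le a\int_0^{r/2}\sigma(B(y,t))\,\frac{dt}{t^{a+1}}+3^au(y;r).
\end{equation}
By monotonicity, \eqref{small} gives $u(y;t)\le(\ve/t)^d$ for $t\le r_0$. We also have $u(y;t)\le u(y)$. Splitting the next integral where these two bounds agree, as in Hedberg's inequality, we obtain
\begin{equation}\label{Hedberg}
a\int_0^{r_0}t^nu(y;t)^p\,\frac{dt}{t^{a+1}}\le a\int_0^\infty t^{2\gamma}\min\{u(y),(\ve/t)^d\}^p\,\frac{dt}t=C_1\ve^{2\gamma}u(y).
\end{equation}

\medskip
\textbf{Case 1:} $\gamma\ge\frac12$. Let $y\in B(x_0,r_0/2)$ and $t\le r_0/4$, and let $\tau$ be the restriction of $\sigma$ to $B(y,2t)$. For $z\in B(y,2t)$ and $s\le r_0$, \eqref{average} and $2\gamma\ge1$ give
\[
\Big(\frac{\tau(B(z,s))}{s^d}\Big)^{2\gamma/d}\le\big(4s\,u(z;s)^{1/d}\big)^{2\gamma}\le C\ve^{2\gamma-1}s\,u(z;s)^{1/d}.
\]
For $s\ge r_0$, $\tau(B(z,s))$ is constant, so the left hand side is at most $C(\ve r_0/s)^{2\gamma}$. By \eqref{small} and Wolff's inequality (Lemma \ref{known:Wolff}),
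\[
\int(I\tau)^p\,dx\le C\ve^{2\gamma}\sigma(B(y,2t)).
\]
On $B(y,t)$ we have $u\le I\tau+3^au(y;t)$. Therefore
\[
\sigma(B(y,t))\le C\ve^{2\gamma}\sigma(B(y,2t))+Ct^nu(y;t)^p.
\]
Inserting this in \eqref{layer} with $r=r_0/2$, and using \eqref{Hedberg}, we get
\[
u(y)\le C\ve^{2\gamma}u(y)+3^au(y;r_0/2).
\]
For small $\ve$ this bounds $u(y)$ wherever it is finite, hence almost everywhere. By lower semicontinuity the bound holds in all of $B(x_0,r_0/2)$.

\medskip
\textbf{Case 2:} condition (c) holds. Let $w=I\nu$, and suppose that $u$ is unbounded in $B(x_0,r_0/2)$. We will find a point at which $\sigma$ dominates $\nu$ at all small scales. Set
\[
\Lambda=4^{a+1},\qquad K=4|B_1|(2^a\Lambda)^p,
\]
and take $\ve$ with $KC_1\ve^{2\gamma}\le\frac14$. Let $\kappa>0$ satisfy $\Lambda^p\kappa^{p-1}\le\frac14$. We call a pair $(y,r)$ \emph{steep} if
\[
\Lambda\max\{u(y;r),\ \kappa w(y)\}\le u(y)<\infty,
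\]
and we call a ball $B(y,t)$ \emph{heavy} if
\[
\sigma(B(y,t))\ge\kappa\,\nu(B(y,4t))+Kt^nu(y;t)^p.
\]

\smallskip
\emph{Claim A. If $(y,r)$ is steep, $y\in B(x_0,r_0)$ and $r\le r_0$, then $B(y,t)$ is heavy for some $t\le r/2$.}

If not, \eqref{layer} and \eqref{Hedberg} would give
\[
u(y)\le4^a\kappa w(y)+KC_1\ve^{2\gamma}u(y)+3^au(y;r)\le\tfrac34u(y).
\]

\smallskip
\emph{Claim B. If $B=B(x,t)$ is heavy, there is $y\in B$ such that $(y,t)$ is steep and}
\begin{equation}\label{dominate}
\kappa\,\nu(B(y,s))\le4\beta_n\,\sigma(B(y,s))\quad\text{for all }s\le3t.
\end{equation}

Here $\beta_n$ is the overlap constant in Besicovitch's covering theorem. We estimate three exceptional subsets of $B$. Where $u(y)<\Lambda u(y;t)$, we have $u(y)<2^a\Lambda u(x;t)$ by \eqref{shift}. So this set has $\sigma$-measure at most $\frac14Kt^nu(x;t)^p$. The set where $u<\Lambda\kappa w$ has $\sigma$-measure at most $(\Lambda\kappa)^p\int_Bw^p\le\frac14\kappa\nu(B)$. The set where \eqref{dominate} fails is covered, with overlap at most $\beta_n$, by balls in $B(x,4t)$ that violate it. So its $\sigma$-measure is at most $\frac14\kappa\nu(B(x,4t))$. Since $B$ is heavy, each of the three bounds is at most $\frac14\sigma(B)$. As $\sigma(B)>0$ and $u<\infty$ $\sigma$-a.e., the claim follows.

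\smallskip
The function $u(\cdot;r_0/2)$ is bounded, the superlevel sets of $u$ are open, and $u,w$ are finite a.e. So we can choose $y_0\in B(x_0,r_0/2)$, and then $\kappa$ small, such that $(y_0,r_0/2)$ is steep. Applying the two claims alternately, we obtain heavy balls $B(y_k,t_k)$ with
\[
t_0\le r_0/4,\qquad t_{k+1}\le t_k/2,\qquad y_{k+1}\in B(y_k,t_k),
\]
such that \eqref{dominate} holds at $y_{k+1}$ for $s\le3t_k$. The points $y_k$ stay in $B(x_0,r_0)$ and converge to some $z\in B(x_0,r_0)$, with $|z-y_k|\le2t_k$.

For $s\in[t_{k+1},t_k]$ we have $B(z,s)\subset B(y_{k+1},3s)\subset B(z,5s)$. Hence
\[
\kappa\,\nu(B(z,s))\le4\beta_n\,\sigma(B(z,5s))\quad\text{for all }s\le t_0.
\]
By \eqref{small} and \eqref{WG}, $W\sigma(z)<\infty$. So $W\nu(z)<\infty$, which means that $z\notin\Sigma$. Thus $u$ is finite and continuous at $z$. But heaviness and \eqref{shift} give $t_k^{-n}\sigma(B(y_k,t_k))\ge Ku(z;3t_k)^p$. In the limit, $|B_1|u(z)^p\ge Ku(z)^p$, contradicting the choice of $K$.
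\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:removable}]
By Lemma \ref{lemma:capacity}, $\Capa(\Sigma)=0$ under either hypothesis. Let $u,A,F$ be as in Definition \ref{def:removable}. By \eqref{WG}, $W\sigma$ is bounded on $A$, so $\mu(A)=0$ by Lemma \ref{known:Wolff}. As there are no atoms, $\mu=0$. Let $S\subset A\cup F$ be the compact set of points near which $u$ is unbounded. Then $u\in\cS_p(S)$, and we must show that $S\subset F$.

Suppose not. Then $u$ is not a bubble, so $u\in\cS_p^H(S)$. If $x$ is a point of $S$ nearest to $y$, then
\begin{equation}\label{transfer}
u(y;r)\le2^aC_0\,u(x;r)\quad\text{for all }r>0.
\end{equation}
For $r\ge|x-y|$ this follows from \eqref{shift}. For smaller $r$, use $u(y;r)\le u(y)\le C_0u(y;|x-y|)$ and the previous case.

Let $\bar G=\sup_{S\setminus F}G(u,\cdot)$, which is finite, and let $\eta>0$. Choose $x_0\in S\setminus F$ and $\delta>0$ with $G_\delta(u,x_0)>\bar G-\eta$. By continuity, the same inequality holds at every $x\in S$ near $x_0$. For these $x$,
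\[
\int_0^\delta u(x;r)^{1/d}\,dr=G(u,x)-G_\delta(u,x)<\eta.
\]
By \eqref{transfer}, $\int_0^\delta u(y;r)^{1/d}dr\le4C_0^{1/d}\eta$ for all $y$ near $x_0$. If $\eta$ is small, Lemma \ref{lemma:eps} applies in a small ball around $x_0$ that avoids $F$. Thus $u$ is bounded near $x_0$, contradicting $x_0\in S$.
\end{proof}

\subsection{Condition (c) and Hausdorff measure}

The covers and the pointwise estimate in the next proof are modeled on \cite[Section 2]{LZ}.

\begin{lemma}\label{lemma:small}
If $\dim_H\Sigma<d$, then \emph{(c)} holds.
\end{lemma}

\begin{proof}
Fix $s\in(\dim_H\Sigma,d)$, and write $l(Q)$ for the side of a cube. We can cover $\Sigma$ by finitely many dyadic cubes with $\sum l(Q)^s$ as small as we wish. If some dyadic cube $P$ has $\sum_{Q\subset P}l(Q)^s>l(P)^s$, replace those cubes by $P$. This lowers both the sum and the number of cubes, so the process stops. Choose such covers $\mathcal Q_1,\mathcal Q_2,\dots$ successively, with $\sum_{\mathcal Q_{j+1}}l(Q)^s\le\frac12\min_{\mathcal Q_j}l(Q)^s$. Let $x_i$ and $r_i$ be the centers and sides of all their cubes $Q_i$. Then $\sum_ir_i^s<\infty$, and
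\begin{equation}\label{packing}
\sum_{Q_i\subset P}r_i^s\le2\,l(P)^s\quad\text{for every dyadic cube }P.
\end{equation}

Fix $q\in(1,p)$ and $\eta=(q-1)(d-s)$. Put $R_i(x)=r_i+|x-x_i|$, $\rho_i=r_i/R_i\le1$, and
\[
f=\sum_ir_i^{d+\eta}R_i^{-n-\eta}=\sum_i\rho_i^{d+\eta}R_i^{-dp}.
\]
Then $\int f\le C\sum r_i^d<\infty$, and $If\le C\sum r_i^dR_i^{-a}=C\sum\rho_i^dR_i^{-d}$.

Fix $x$. For $k\in\mathbb Z$ let $J_k=\{i:2^{-k-1}<R_i(x)\le2^{-k}\}$ and $\theta_k=\sum_{J_k}\rho_i^d$. By \eqref{packing}, $\sum_{J_k}\rho_i^s\le C$. Hence $\theta_k\le C$ and, by H\"older's inequality,
\[
\theta_k^q\le C\sum_{J_k}\rho_i^{d+\eta}\le C2^{-kdp}f(x).
\]
Therefore
\[
If(x)\le C\sum_k2^{kd}\theta_k\le C\sum_k\min\big\{2^{kd},\ f(x)^{1/q}\,2^{kd(1-p/q)}\big\}\le Cf(x)^{1/p}.
\]
So $\nu=tf\,dx$ satisfies $(I\nu)^p\,dx\le\nu$ for small $t>0$. Each point of $\Sigma$ lies in cubes $Q_i$ of arbitrarily small size, and $\nu(Q_i)\ge ctr_i^d$. Hence $W\nu\equiv\infty$ on $\Sigma$.
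\end{proof}

\begin{lemma}\label{lemma:large}
If $\gamma<\frac12$ and \emph{(c)} holds, then $\cH^d(\Sigma)=0$.
\end{lemma}

\begin{proof}
Put $\theta_Q=\nu(Q)\,l(Q)^{-d}$. There are finitely many shifted dyadic grids such that every ball lies in a cube of comparable size from one of them. So it is enough to fix one grid, keep only its cubes of side at most $1$, and show that $\sum_{Q\ni x}\theta_Q^{1/d}<\infty$ for $\cH^d$-a.e.\ $x$.

For each cube $P$ we have the Carleson estimate
\[
\sum_{Q\subset P}\theta_Q^{p-1}\nu(Q)=\int_P\sum_{Q\subset P}\big(\nu(Q)\,l(Q)^{-a}\big)^p1_Q\,dx\le K\int_P(I\nu)^p\,dx\le K\nu(P),
\]
with $K=K(n,\gamma)$. In particular $\theta_P^{p-1}\le K$. Let $S_Q=\sum_{Q'\supset Q}\theta_{Q'}^{p-1}$ and, for $j\geq0$, let $\Omega_j$ be the union of the cubes with $S_Q>3Kj$. A maximal such cube $P$ has $S_P\le3Kj+K$. So $\sum_{Q\subset P}\theta_Q^{p-1}1_Q>2K$ on $P\cap\Omega_{j+1}$, and the Carleson estimate gives $\nu(P\cap\Omega_{j+1})\le\frac12\nu(P)$. Hence $\nu(\Omega_j)\le2^{-j}\nu(\R^n)$.

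Let $Z_j$ be the union of the cubes with $S_Q>3Kj$ and $\theta_Q>2^{-j/2}$. The maximal ones satisfy
\[
\sum l(Q)^d\le2^{j/2}\nu(\Omega_j)\le2^{-j/2}\nu(\R^n).
\]
So $\cH^d$-a.e.\ $x$ lies in only finitely many $Z_j$. Fix such an $x$. The cubes $Q\ni x$ with $3Kj<S_Q\le3K(j+1)$ satisfy $\sum\theta_Q^{p-1}\le4K$ and, for large $j$, $\theta_Q\le2^{-j/2}$. Since $\frac1d-(p-1)=\frac{1-2\gamma}{d}>0$, summing over $j$ gives $\sum_{Q\ni x}\theta_Q^{1/d}<\infty$.
\end{proof}

\section{Conclusion of the proof}\label{sec:conclusion}

\subsection{Blow-up sets}

\begin{proof}[Proof of Theorem \ref{teo:blowup}]
Let $u=I\sigma$ be an admissible solution with $u\equiv\infty$ on $\Sigma$, and let $\tau$ be a measure on $\Sigma$ with bounded potential. Then $I\tau\le C(1+|x|)^{-a}$, so
\[
\int u\,d\tau=\int I\tau\,d\sigma\le Cu(0;1)<\infty.
\]
Hence $\tau=0$, and $\Sigma$ is polar.

Conversely, let $\Sigma$ be polar. By Lemma \ref{lemma:polar}, Proposition \ref{prop:main} applies with $\Psi=V$ and $E_j=\Sigma$. It gives a global solution with $u\equiv\infty$ on $\Sigma$ and $\int u^p\le m$, where $m$ is as small as we wish. This $u$ is lower semicontinuous and smooth outside $\Sigma$, so it blows up exactly at $\Sigma$. Fast decay follows from \eqref{nearest}, and the upper bound from \eqref{Harnack} and \eqref{universal}.
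\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:support}]
Take $\Psi=V$, and let the $E_j$ be increasing finite sets whose union is dense in $\Sigma$. Finite sets are polar. The solution given by Proposition \ref{prop:main} is infinite on a dense subset of $\Sigma$. By lower semicontinuity, it is essentially unbounded near each point of $\Sigma$.
\end{proof}

\subsection{Complete metrics}

\begin{proof}[Proof of Theorem \ref{teo:complete}]
Clearly (a) implies (b). If (b) holds, then $\sigma\ge u^{p^*}dx$, and $W\sigma\equiv\infty$ on $\Sigma$ by Lemma \ref{lemma:complete}. This is (c). By Lemma \ref{lemma:capacity}, (c) implies $\Capa(\Sigma)=0$.

Now assume that (c) holds, or that $\gamma\ge\frac12$ and $\Capa(\Sigma)=0$. By Proposition \ref{prop:removable}, we can apply Proposition \ref{prop:main} with $\Psi=G$ and $E_j=\Sigma$. We obtain a fast-decaying global solution with $G(u,\cdot)\equiv\infty$ on $\Sigma$. Its Kelvin transform solves the same equation and is bounded near the origin, so the metric extends smoothly across $\infty$. The metric is admissible, and it is complete by \eqref{WG} and Lemma \ref{lemma:complete}. This proves the equivalence of (a), (b) and (c), as well as statement \emph{i.}

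Statement \emph{ii.}\ is contained in Lemmas \ref{lemma:small} and \ref{lemma:large}. If $\Sigma$ is a point, Proposition \ref{prop:range} shows that an admissible metric with $Q_\gamma\equiv1$ is given by a bubble, so it is incomplete.
\end{proof}

Corollary \ref{coro:manifolds} follows from Theorem \ref{teo:complete} and Lemma \ref{known:Wolff} \emph{iii.} Note that $d$ is not an integer when $\gamma<\frac12$, so in that case $k_i\le d$ means $k_i<d$.

For Corollary \ref{coro:scalar} it only remains to check admissibility. Schoen and Yau \cite{SY} proved that, if a domain $\Omega\subset\Sp^n$ carries a complete conformal metric of constant positive scalar curvature, then $\partial\Omega$ has zero Newtonian capacity. Such a set does not disconnect the sphere, so $\Sigma=\Sp^n\setminus\Omega$ equals $\partial\Omega$. The positive superharmonic function $u$ extends superharmonically across $\Sigma$. Since it is $O(|x|^{2-n})$ at infinity, it is the potential of a finite measure.

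\section{Appendix}

\subsection{Results used in the proofs}

The covering and differentiation theorems of Besicovitch, and the relations between polar sets and Hausdorff measure, can be found in \cite[Chapters 2 and 8]{Mattila}. We also use the following two results.

\begin{lemma}[\cite{CLO,Li}]\label{known:bubble}
Every positive, locally bounded solution of $u=I(u^{p^*})$ in $\R^n$ has the form
\[
u(x)=c\,\Big(\frac{\lambda}{\lambda^2+|x-\xi|^2}\Big)^d,\qquad\lambda>0,\quad\xi\in\R^n,
\]
where $c=c(n,\gamma)$. Its mass is $\lim_{|x|\to\infty}|x|^au(x)=c\lambda^d$.
\end{lemma}

\begin{lemma}[{\cite{HW}, \cite[Sections 2.2, 4.5 and 5.1]{AH}}]\label{known:Wolff}
Let $E\subset\R^n$ be compact.
\begin{itemize}
\item[i.] For every measure $\tau$,
\[
\int(I\tau)^{p^*}dx\le C(n,\gamma)\int\!\int_0^\infty\Big(\frac{\tau(B(z,s))}{s^d}\Big)^{2\gamma/d}\,\frac{ds}{s}\,d\tau(z).
\]
\item[ii.] $\Capa(E)>0$ if and only if $E$ carries a finite measure $\tau\ne0$ with $\int W\tau\,d\tau<\infty$.
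\item[iii.] If $\cH^d(E)<\infty$, then $\Capa(E)=0$. If $\Capa(E)=0$, then $\dim_HE\le d$.
\end{itemize}
\end{lemma}

\subsection{Admissibility for $\gamma\le1$}\label{sub:admissible}

Let $\gamma\le1$, and let $u$ be a smooth solution of \eqref{problem} that blows up exactly at $\Sigma$. If $\gamma<1$ we assume, as usual, that $\int u\,(1+|x|)^{-n-2\gamma}dx<\infty$, so that the operator is defined.

Let $\phi$ be smooth, concave and non-decreasing, with $\phi(t)=t$ for $t\le1$ and $\phi$ constant for $t\ge2$. The function $u_L=L\phi(u/L)$ is smooth and bounded on $\R^n$. Outside $\Sigma$, concavity gives $(-\Delta)^\gamma u_L\ge\phi'(u/L)u^p\ge0$. On $\Sigma$ we also have $(-\Delta)^\gamma u_L\ge0$, because $u_L$ attains its maximum there. So the increasing limit $u$ is superharmonic of order $2\gamma$.

By the Riesz decomposition theorem \cite[Chapter I]{Landkof}, $u=c_{n,\gamma}I\sigma+c$ for a measure $\sigma$ and a constant $c\ge0$. In particular $|\Sigma|=0$. Since $\sigma=u^p\,dx$ outside $\Sigma$ and $I(1)\equiv\infty$, we must have $c=0$. Hence $u$ is admissible.

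\end{document}
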